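\documentclass[11pt]{amsart}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\norm}[1]{\lVert #1\rVert^2}
\newcommand{\Char}{\mathrm{Char}}

\title{Integer alternating surgeries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which double branched covers of alternating links arise by integer surgery on a knot in $S^3$: the changemaker obstruction of Greene is the only obstruction. Together with McCoy's theorem for non-integer slopes, this solves the realization problem for alternating surgeries. Every changemaker embedding of the Goeritz lattice is realized by a knot with the predicted Alexander polynomial, and there is an equivalent criterion in terms of Tait graphs. The knots are constructed from flat embeddings of graphs which need not be planar. As an application, we answer a question of Baker, Kegel and McCoy on the possible sets of alternating surgery slopes.
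\end{abstract}

\maketitle

\section{Introduction}

Write $S^3_{p/q}(\kappa)$ for the result of $p/q$-surgery on a knot $\kappa\subseteq S^3$. For any family of 3-manifolds one would like to know which of its members are of this form, and which knots produce them. This paper answers the first of these questions for the double branched covers $\Sigma(L)$ of non-split alternating links $L$. A surgery yielding such a manifold is called an \emph{alternating surgery}.

A reduced alternating diagram $D$ for $L$ has two Tait graphs, the white graph $G$ and its planar dual $G^*$. The \emph{Goeritz lattice} $\Lambda_D$ is the positive-definite graph lattice of $G$. We follow the colouring convention of \cite[Section~5.1]{Thesis}, under which $\Sigma(L)$ bounds a 4-manifold with intersection form $\Lambda_D$. Homeomorphisms preserve orientation.

\begin{defn}
A vector $\sigma=(\sigma_0,\dots,\sigma_n)\in\Z^{n+1}$ is a \emph{changemaker vector} if $\sigma_0=1$ and
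\[\sigma_{k-1}\leq\sigma_k\leq 1+\sigma_0+\dots+\sigma_{k-1}\quad\text{for }1\leq k\leq n.\]
If $\norm{\sigma}=p$, then $\langle\sigma\rangle^\bot\subseteq\Z^{n+1}$ is a \emph{$p$-changemaker lattice}. The entries $\sigma_k\geq2$ are its \emph{stable coefficients}.
\end{defn}

Greene showed that if $\Sigma(L)\cong S^3_{-p}(\kappa)$ for an integer $p\geq1$, then $\Lambda_D$ is a $p$-changemaker lattice \cite{GreeneCabling,GreeneLRP}; see \cite[Corollary~5.3]{Thesis}. Our main result is the converse.

\begin{thm}\label{thm:main}
Let $L$ be a non-split alternating link with a reduced alternating diagram $D$, and let $p\geq1$ be an integer. The following are equivalent:
\begin{enumerate}[(i)]
\item there is a knot $\kappa\subseteq S^3$ with $\Sigma(L)\cong S^3_{-p}(\kappa)$;
\item $\Lambda_D$ is isomorphic to a $p$-changemaker lattice $\langle\sigma\rangle^\bot\subseteq\Z^{n+1}$.
\end{enumerate}
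Moreover, for any $\sigma$ as in (ii), the knot $\kappa$ can be chosen so that the torsion coefficients of its Alexander polynomial satisfy
\begin{equation}\label{eq:torsion}
8t_i(\kappa)=\min_{\substack{\chi\in\Char(\Z^{n+1})\\ |\chi\cdot\sigma|=p-2i}}\norm{\chi}-(n+1)
\qquad\text{for }0\leq i\leq p/2.
\end{equation}
\end{thm}

McCoy proved the corresponding equivalence for slopes $p/q$ with $p>q>1$ \cite{McCoyNonint}, \cite[Theorem~7.2]{Thesis}. Theorem~\ref{thm:main} removes the hypothesis $q>1$. With $p/q$-changemaker lattices defined as in \cite{Thesis}, the two results combine as follows.

\begin{cor}
For any rational number $p/q\geq1$, the manifold $\Sigma(L)$ arises by $-p/q$-surgery on a knot in $S^3$ if and only if $\Lambda_D$ is isomorphic to a $p/q$-changemaker lattice.
\end{cor}

Positive slopes are covered by reflecting, and only the unknot has alternating surgeries with $|p/q|<1$ \cite[Proposition~7.3]{Thesis}.

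For integer slopes, realization theorems were previously available for particular families, notably the lens spaces \cite{GreeneLRP} and the prism manifolds \cite{PrismI,PrismII}. These were proved by listing the relevant changemaker lattices and comparing the list with known families of knots. Our argument involves no enumeration. On the other hand, it does not place $\kappa$ in a previously known family, as Greene does with the Berge knots. Nor does it determine all the knots with a given alternating surgery, a problem which contains the Berge conjecture.

\subsection{Marked graphs}
McCoy realizes every non-integer alternating surgery by a knot in the class $\mathcal D$, obtained by applying the Montesinos trick to almost-alternating diagrams of the unknot. Integer surgeries are more varied. Baker and Luecke found asymmetric knots with alternating surgeries \cite{BakerLuecke}, and Baker, Kegel and McCoy found knots with alternating surgeries whose Alexander polynomials do not occur in $\mathcal D$ \cite{BKM}. We accommodate such examples by allowing the Tait graph of the almost-alternating diagram to be non-planar.

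Graphs are finite and may have loops and multiple edges. A \emph{bond} is a minimal edge cut.

\begin{defn}
A \emph{marked graph} $(\Gamma,d)$ is a connected graph with a distinguished edge. If $a,b,c,d$ are distinct edges such that $\{d,a,b\}$ is a bond and $\{d,a,c\}$ is a cycle, then the marked graph $(\Gamma/b\setminus c,d)$, obtained by contracting $b$ and deleting $c$, is a \emph{reduction} of $(\Gamma,d)$.

A marked graph is \emph{basic} if every block not containing $d$ is a single edge or loop, and the block containing $d$ is one of the following: a single edge or loop; a cycle of length at least two with $d$ added parallel to one of its edges; or the planar dual of such a graph. A marked graph is \emph{unknotted} if a sequence of reductions makes it basic.
\end{defn}

We use three operations which turn a connected plane graph $H$ into a marked graph.
\begin{itemize}
\item A \emph{join} adds an edge $d$ between any two, possibly equal, vertices.
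\item A \emph{split} takes two non-loop edges $a,c$ at a vertex $w$, moves their ends at $w$ to a new vertex $v$, and adds an edge $d=vw$.
\item A \emph{lantern move} takes a path $a,b,c$ through distinct vertices $v_0,v_1,v_2,v_3$, where $a$ and $b$ are consecutive in the cyclic order at $v_1$, and replaces these edges by $r=v_0v_2$, $s=v_1v_3$ and $d=v_0v_3$.
\end{itemize}

The following is the integer counterpart of McCoy's diagrammatic criterion \cite[Theorem~7.1]{Thesis}.

\begin{thm}\label{thm:graphs}
Let $L$ be a non-split alternating link with a reduced alternating diagram $D$. Then $\Sigma(L)$ arises by integer surgery on a knot in $S^3$ if and only if, after mutating $D$, a join, split or lantern move on one of its Tait graphs yields an unknotted marked graph.
\end{thm}

\subsection{Sets of alternating slopes}
A non-trivial knot with a positive alternating surgery has stable coefficients $\rho_1\leq\dots\leq\rho_l$, which are determined by its Alexander polynomial through \eqref{eq:torsion} \cite[Section~2.5]{Thesis}. Set
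\[N=\sum_i\rho_i^2+\max_k\Big(\rho_k-\sum_{i<k}\rho_i\Big).\]
By \cite[Theorem~1.2]{BKM}, if the knot is in $\mathcal D$, then every slope in $[N-1,N]$ is an alternating surgery slope. If its Alexander polynomial does not occur in $\mathcal D$, then its alternating surgery slopes form a subset of $\{N-1,N\}$. Baker, Kegel and McCoy realized the subsets $\{N-1\}$ and $\{N-1,N\}$, and asked whether $\{N\}$ occurs.

\begin{thm}\label{thm:example}
There is a knot with $N=250$ whose only alternating surgery slope is $250$.
\end{thm}

\subsection{The method}
In Section~\ref{sec:lattices} we show that the first coordinate of a changemaker embedding of a graph lattice is a sum of at most two edges. In Section~\ref{sec:plane} we show that in a plane graph these edges can be brought close together. Section~\ref{sec:flat} associates 3-manifolds to spatial graphs and shows that an unknotted marked graph gives $S^3$. The theorems are proved in Section~\ref{sec:main}.

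Several ingredients are borrowed. Standard bases are due to Greene \cite{GreeneLRP}. A reduction is a graph-theoretic form of the untongue and untwirl moves of Tsukamoto \cite{Tsukamoto}, combined with a flype. Inducting along these moves, using a standard basis to preserve the changemaker condition, is McCoy's strategy for half-integer surgeries \cite{McCoyUnknot}, \cite[Chapter~6]{Thesis}. Lemma~\ref{lem:bound} extends to arbitrary vectors a bound which he proved for sums of vertices. For plane graphs, the manifolds of Section~\ref{sec:flat} are given by the familiar surgery diagrams of \cite{OSdouble}, also studied as chainmail links \cite{Agol}. Trading one surgery for several along a planar surface is in the spirit of the lashings of \cite{BakerLuecke}.

\section{Lattices}\label{sec:lattices}

\subsection{Unimodular systems}
We need to treat cuts and flows simultaneously. Let $\Lambda$ be a free abelian group of rank $n$. A \emph{unimodular system} on $\Lambda$ is a finite indexed family $E$ in $\Lambda^*$ which spans $\Lambda^*\otimes\Q$, and in which any $n$ independent members form a basis of $\Lambda^*$. We call the members \emph{edges}. To \emph{orient} an edge is to choose between it and its negative. The pairing
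\[x\cdot y=\sum_{e\in E}e(x)e(y)\]
makes $\Lambda$ a positive-definite lattice. The \emph{support} of $x$ is the set of edges with $e(x)\neq0$. A \emph{bond} is a non-zero vector of minimal support on which every edge takes a value in $\{0,\pm1\}$. A non-zero vector is \emph{irreducible} if it is not a sum $x+y$ of non-zero vectors with $x\cdot y\geq0$.

We use three standard facts. The first is due to Tutte \cite{Tutte}, the second is linear programming duality for totally unimodular matrices \cite[Chapter~19]{Schrijver}, and the third follows from the Cauchy--Binet formula.
\begin{enumerate}[(U1)]
\item Every vector is a sum of bonds $x_i$ with $e(x_i)e(x_j)\geq0$ for all $e,i,j$. In particular, irreducible vectors and primitive vectors of minimal support are bonds.
\item The least number of oriented edges, with repetition allowed, whose sum is a given $\phi\in\Lambda^*$ equals $\max\{\phi(x)\mid x\in\Lambda,\ |e(x)|\leq1\text{ for all }e\in E\}$.
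\item If $\Lambda$ has discriminant one, then the non-zero edges form a basis of $\Lambda^*$.
\end{enumerate}
We \emph{contract} a non-zero edge $a$ by restricting the other edges to $\ker a$, and \emph{delete} an edge by omitting it. The result is a unimodular system provided that the remaining edges still span.

A connected graph $G$ with vertex set $V$ gives two unimodular systems. The \emph{cut system} is defined on $\Z^V/\Z(1,\dots,1)$, where an edge oriented from $u$ to $z$ acts by $x\mapsto x(u)-x(z)$. The resulting lattice is the graph lattice of $G$. Its bonds are the indicator functions of the sides of the bonds of $G$, and its minimal dependent sets are the cycles of $G$. The \emph{flow system} is defined on $H_1(G;\Z)$, where an edge acts by taking its coefficient. Passing from cuts to flows exchanges bonds with cycles and contraction with deletion.

If $G$ is a plane graph, we identify each oriented edge with the dual edge crossing it from left to right. The cut system of $G$ is then the flow system of $G^*$.

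\subsection{Changemaker pairs}
\begin{defn}\label{def:pair}
Let $E$ be a unimodular system on $\Lambda$ and let $\delta\in\Lambda^*$. We call $(E,\delta)$ a \emph{changemaker pair} if there is a basis $f_1,\dots,f_n$ of $\Lambda^*$ such that
\begin{equation}\label{eq:form}
\sum_{e\in E}e^2=\delta^2+f_1^2+\dots+f_n^2
\end{equation}
as quadratic forms, and the coefficients of $\delta=\sum\sigma_jf_j$ satisfy
\begin{equation}\label{eq:cm}
|\sigma_k|\leq2+|\sigma_1|+\dots+|\sigma_{k-1}|\quad\text{for all }k.
\end{equation}
\end{defn}

Suppose that $\Lambda=\langle\sigma\rangle^\bot\subseteq\Z^{n+1}$ is a changemaker lattice, and let $\e_0,\dots,\e_n$ be the orthonormal basis. Then $\delta(x)=x\cdot\e_0$ and $f_j(x)=-x\cdot\e_j$ make $(E,\delta)$ a changemaker pair.

The inequalities \eqref{eq:cm} imply that the subset sums of $(1,|\sigma_1|,\dots,|\sigma_k|)$ fill an interval of integers for each $k$. Conversely, this property for $k=n$ implies \eqref{eq:cm} once the non-zero $|\sigma_j|$ are put in increasing order \cite{Brown}. So, given a changemaker pair, we will always assume that
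\[0<\sigma_1\leq\dots\leq\sigma_m\quad\text{and}\quad\sigma_{m+1}=\dots=\sigma_n=0.\]
If $\delta\neq0$, then $\sigma_1\in\{1,2\}$. We also note the following.
\begin{equation}\label{eq:sums}
\text{If $0\leq t\leq1+\sigma_1+\dots+\sigma_{k-1}$, then $t$ or $t-1$ is a subset sum of $\sigma_1,\dots,\sigma_{k-1}$.}
\end{equation}

\begin{lem}\label{lem:bound}
If $(E,\delta)$ is a changemaker pair, then every $x\in\Lambda$ satisfies
\[\delta(x)\leq2+\sum_{e\in E}\lfloor e(x)^2/4\rfloor.\]
Consequently, $\delta$ is a sum of at most two oriented edges.
\end{lem}
\begin{proof}
We may assume $\delta(x)\geq3$, so that $f_j(x)>0$ for some $j\leq m$. Let $g\leq m$ be minimal with $f_g(x)\geq0$. Applying \eqref{eq:sums} with $t=\sigma_g-1$ gives $A\subseteq\{1,\dots,g-1\}$ such that $\varepsilon=\sigma_g-\sum_{j\in A}\sigma_j$ lies in $\{1,2\}$. Define $z\in\Lambda$ by $f_g(z)=1$, $f_j(z)=-1$ for $j\in A$, and $f_j(z)=0$ otherwise. Then $\delta(z)=\varepsilon$, and \eqref{eq:form} gives
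\begin{align*}
z\cdot(x-z)&=\varepsilon(\delta(x)-\varepsilon)+(f_g(x)-1)+\sum_{j\in A}(-f_j(x)-1)\\
&\geq\varepsilon(\delta(x)-\varepsilon)-1\geq\delta(x)-2.
\end{align*}
On the other hand, $e(z)(e(x)-e(z))\leq\lfloor e(x)^2/4\rfloor$ for every edge $e$. This proves the inequality. The last statement follows from (U2).
\end{proof}

The next lemma provides a version of Greene's standard basis.

\begin{lem}\label{lem:standard}
If $(E,\delta)$ is a changemaker pair, then there are bonds $\nu_1,\dots,\nu_n$ such that
\begin{equation}\label{eq:triangular}
f_k(\nu_k)=1,\qquad f_j(\nu_k)=0\text{ for }j>k,\qquad |f_j(\nu_k)|\leq1\text{ for }j<k.
\end{equation}
\end{lem}
\begin{proof}
We take $f_k(\nu_k)=1$, $f_j(\nu_k)=-1$ for $j\in A$, and $f_j(\nu_k)=0$ otherwise, for a suitable $A\subseteq\{1,\dots,k-1\}$. By (U1), it suffices to make $\nu_k$ irreducible. If $k>m$, then $A=\emptyset$ gives a vector of norm one. If $k\leq m$, then \eqref{eq:cm} and \eqref{eq:sums} allow us to arrange that either $\delta(\nu_k)\in\{0,1\}$, or $\delta(\nu_k)=2$ and $A=\{1,\dots,k-1\}$.

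Suppose that $\nu_k=x+y$ with $x,y\neq0$ and
\[x\cdot y=\delta(x)\delta(y)+\sum_jf_j(x)f_j(y)\geq0.\]
Each term $f_j(x)f_j(y)$ is at most zero. If they all vanish, then we may assume $f_k(y)=0$. The non-zero coordinates of $y$ then equal $-1$ and have indices in $A$. Thus $\delta(y)<0<\delta(x)$, which gives $x\cdot y<0$, a contradiction.

Otherwise we must have $\delta(x)=\delta(y)=1$, and there is exactly one non-zero term $f_g(x)f_g(y)$, which equals $-1$. This forces $f_g(\nu_k)=0$, and hence $g>k$. Again we may assume $f_k(y)=0$, so that $1=\delta(y)=\pm\sigma_g-\sum_{j\in A'}\sigma_j$ for some $A'\subseteq A$. It follows that $0<\sigma_g<\sigma_k$, which is impossible for $g>k$.
\end{proof}

\begin{rem}\label{rem:criterion}
Conversely, suppose that \eqref{eq:form} holds and that there are vectors $\nu_k$ satisfying \eqref{eq:triangular} and $|\delta(\nu_k)|\leq2$. Then $(E,\delta)$ is a changemaker pair, because $\sigma_k=\delta(\nu_k)-\sum_{j<k}\sigma_jf_j(\nu_k)$.
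\end{rem}

\subsection{Reducing the rank}
\begin{lem}\label{lem:reduce}
Let $(E,\delta)$ be a changemaker pair with $\delta=a+c\neq0$, where $a$ and $c$ are distinct oriented edges.
\begin{enumerate}[(i)]
\item If $\sigma_1=1$, then, after possibly exchanging $a$ and $c$, the bond $\nu_1$ has support $\{a,a'\}$ for some edge $a'\neq a,c$. Moreover, $(E/a'\setminus c,\delta)$ is a changemaker pair.
\item If $\sigma_1=2$, then the support of $\nu_1$ consists of five edges $a,c,b_1,b_2,b_3$, and $a(\nu_1)=c(\nu_1)=1$. Orient the $b_i$ so that $b_i(\nu_1)=1$, and put $\delta'=b_1+b_2+b_3-a-c$. Then $(E/a\setminus c,\delta')$ and $(E/c\setminus a,\delta')$ are changemaker pairs.
\end{enumerate}
\end{lem}
\begin{proof}
We have $\delta(\nu_1)=\sigma_1$ and $\norm{\nu_1}=\sigma_1^2+1$, which gives the statements about supports. Since $\nu_1$ generates the common kernel of $f_2,\dots,f_n$, these functionals restrict to a basis of $(\ker e)^*$ for any edge $e$ in the support of $\nu_1$.

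(i) We have $a(\nu_1)=1$, and we orient $a'$ so that $a'(\nu_1)=-1$. Computing the pairing with $\nu_1$ from both sides of \eqref{eq:form} gives $a-a'=\delta+f_1$, that is, $f_1=-a'-c$. Thus $f_1^2=c^2$ on $\ker a'$, and \eqref{eq:form} holds for $(E/a'\setminus c,\delta)$ with the basis $f_2,\dots,f_n$. In particular, the remaining edges span.

For $k\geq2$, the vectors $\nu_k'=\nu_k+a'(\nu_k)\nu_1$ lie in $\ker a'$ and satisfy \eqref{eq:triangular} for this basis. Also,
\[\delta(\nu_k')=a(\nu_k)+a'(\nu_k)+c(\nu_k).\]
As $\nu_k$ is a bond other than $\pm\nu_1$, its support cannot contain both $a$ and $a'$. So $|\delta(\nu_k')|\leq2$ and Remark~\ref{rem:criterion} applies.

(ii) Pairing with $\nu_1$ now gives $a+c+b_1+b_2+b_3=2\delta+f_1$, so $f_1=\delta'$. On $\ker a$ we have $\delta=c$. Hence \eqref{eq:form} holds for $(E/a\setminus c,\delta')$ with the basis $f_2,\dots,f_n$. For $k\geq2$, the vectors $\nu_k'=\nu_k-a(\nu_k)\nu_1\in\ker a$ satisfy $|\delta'(\nu_k')|=|f_1(\nu_k)-a(\nu_k)|\leq2$, and Remark~\ref{rem:criterion} applies again. The roles of $a$ and $c$ are symmetric.
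\end{proof}

\section{Plane graphs}\label{sec:plane}

A \emph{model} of a connected plane graph $G$ is a connected plane graph with the same oriented edge set and the same cut system. If $G$ is the white graph of a reduced alternating diagram, then any model of $G$ is the white graph of a mutant diagram, and so determines the same double branched cover \cite{GreeneMutation}.

Two oriented edges are \emph{aligned at a vertex} if it is the head of both or the tail of both. They are \emph{aligned at a face} if it lies to the left of one and to the right of the other. Two edges form a \emph{corner} at a vertex if they are consecutive in the cyclic order there.

\begin{defn}\label{def:close}
Two oriented edges $a$ and $c$ in a plane graph are \emph{close} if either
\begin{enumerate}[(A)]
\item they share a vertex or a face; or
\item after possibly exchanging $a$ and $c$, there is a third oriented edge $b$ such that $a$ and $b$ are aligned at a vertex where they form a corner, and $b$ and $c$ are aligned at a vertex or a face.
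\end{enumerate}
\end{defn}

\begin{rem}\label{rem:corner}
If $a,b,c$ lie in one block, then, up to a change of model, we may replace ``form a corner'' in (B) by ``share a face''. Indeed, each face of the block is bounded by a cycle, so $a$ and $b$ form a corner of the block at their common vertex. We can then reattach all the other blocks at a different corner.
\end{rem}

\begin{prop}\label{prop:close}
Let $G$ be a connected plane graph with cut system $E$. Suppose that $(E,\delta)$ is a changemaker pair with $\delta=a+c\neq0$, where $a$ and $c$ are distinct oriented edges which are not loops. Then $a$ and $c$ are close in some model of $G$.
\end{prop}
\begin{proof}
We use induction on the number of edges, treating the two values of $\sigma_1$ separately.

\medskip
\noindent\textbf{Case $\sigma_1=2$.} We may assume that $a$ and $c$ have no common vertex. Let $a$ run from $u_1$ to $z_1$ and $c$ from $u_2$ to $z_2$. In the notation of Lemma~\ref{lem:reduce}(ii), $\nu_1$ is the indicator function of a set $R$, and $a,c,b_1,b_2,b_3$ all point out of $R$. Let $k_i$ be the number of ends of $b_i$ in $\{u_1,z_1,u_2,z_2\}$.

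Consider the four functions $x$ which take the values
\[(0,0,0,1),\quad(1,1,0,1),\quad(0,1,0,0),\quad(0,1,1,1)\]
on $(u_1,z_1,u_2,z_2)$ and agree with the indicator function of $R$ elsewhere. Each has $\{a(x),c(x)\}=\{0,-1\}$ and $|e(x)|\leq1$ for all $e$. Applying Lemma~\ref{lem:bound} to one of the two pairs in Lemma~\ref{lem:reduce}(ii) gives $\delta'(x)\leq2$, that is,
\[b_1(x)+b_2(x)+b_3(x)\leq1.\]
The sum of the four functions equals $1$ at the $u_j$, $3$ at the $z_j$, $4$ on the rest of $R$, and $0$ elsewhere. So $b_i$ takes the value $4-3k_i$ on this sum. Adding the four inequalities gives $12-3\sum k_i\leq4$, and hence
\begin{equation}\label{eq:ends}
k_1+k_2+k_3\geq3.
\end{equation}

The five edges form a directed cycle in $G^*$, and in particular lie in one block. Any two which are consecutive on this cycle are aligned at a face. Any two which share a vertex are aligned there. If $a$ and $c$ are consecutive, then (A) holds. Otherwise we may take the cyclic order to be $a,b_1,c,b_2,b_3$. If $k_1\geq1$, then (B) holds with $b=b_1$, by Remark~\ref{rem:corner}.

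If $k_1=0$, then by \eqref{eq:ends} and symmetry we may assume $k_2=2$ and $k_3\geq1$. If $b_2$ has one end on $a$ and the other on $c$, then (B) holds with $b=b_2$, since $b_2$ also shares a face with $c$. If not, then $b_2$ is parallel to $a$ or $c$. Redraw it next to that edge, on the side facing $b_1$. Now $b_3$ is consecutive to both $a$ and $c$, so (B) holds with $b=b_3$.

\medskip
\noindent\textbf{Case $\sigma_1=1$.} In the notation of Lemma~\ref{lem:reduce}(i), let $G_1=G/a'$ and $G'=G_1\setminus c$. Since $\{a,a'\}$ is a bond, subdividing $a$ in any model of $G_1$ gives a model of $G$, and either half may be labelled $a$. Definition~\ref{def:close} involves at most one end of $a$, so it suffices to find a model of $G_1$ in which $a$ and $c$ are close.

If $a$ is a loop of $G_1$, then we move it to an end of $c$. The edge $c$ is not a loop of $G_1$, because $c(\nu_1)=0$ shows that it is not parallel to $a'$. So we may assume that in $G_1$ the edge $a$ runs from $u_1$ to $z_1$ and $c$ from $u_2$ to $z_2$, where these four vertices are distinct. By Lemmas~\ref{lem:reduce}(i) and~\ref{lem:bound}, the functional
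\[\delta(x)=x(u_1)+x(u_2)-x(z_1)-x(z_2)\]
is a sum of two oriented edges of $G'$. Their tails must be $u_1,u_2$ and their heads must be $z_1,z_2$.

Suppose first that one of them, $c'$, runs from $u_2$ to $z_2$. Then $\delta=a+c'$ in $G'$, and by induction $a$ and $c'$ are close in a model of $G'$. Definition~\ref{def:close} involves at most one side of $c'$. Add $c$ parallel to $c'$ on the other side, and exchange the labels of these two edges. This gives the required model of $G_1$.

Otherwise $G'$ has an edge $b$ from $u_2$ to $z_1$ and an edge $b'$ from $u_1$ to $z_2$. Then $a,b,c,b'$ is a 4-cycle $C$ in $G_1$, and each of $b,b'$ is aligned at a vertex with each of $a,c$. By Remark~\ref{rem:corner}, it is enough to show that one of $a,c$ shares a face with one of $b,b'$.

Let $\nu$ be the first bond given by Lemma~\ref{lem:standard} for the changemaker pair on $G'$. It is also a bond of $G_1$, and
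\[a(\nu)+c(\nu)=b(\nu)+b'(\nu)=\delta(\nu)\in\{1,2\}.\]
If $\delta(\nu)=1$, then $\nu$ has at most three edges in $G_1$, including one of $a,c$ and one of $b,b'$. Any two edges of such a bond share a face. If $\delta(\nu)=2$, then $\nu$ has six edges in $G_1$, including all of $C$. The corresponding dual cycle crosses $C$ in one direction at $a$ and $c$, and in the other at $b$ and $b'$. These two kinds of crossing therefore alternate along it. As there are only two other edges, one of $a,c$ is consecutive to one of $b,b'$, as required.
\end{proof}

\section{Spatial graphs and surgery}\label{sec:flat}

\subsection{The manifold of a spatial graph}
Let $\Gamma\subseteq S^3$ be a connected piecewise-linear graph. Let $M$ be the complement of small open balls around its vertices. The double $W$ of $M$, oriented as the first copy of $M$, is a connected sum of copies of $S^1\times S^2$. Each oriented edge $e$ doubles to an oriented knot $K_e\subseteq W$, with meridian $\mu_e$. Doubling a push-off of $e$ gives a longitude $\lambda_e$. This does not depend on the push-off, since twists in the two halves cancel.

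\begin{defn}
Let $Y(\Gamma)$ be the result of surgery on every $K_e$ with slope $\lambda_e-\mu_e$. If $d$ is a marked edge, define $Y(\Gamma,d)$ in the same way, but with slope $\lambda_d+\mu_d$ on $K_d$.
\end{defn}

Using the slope $\mu_e$ on $K_e$ has the effect of deleting $e$. If $e$ is not a loop, then using the slope $\lambda_e$ has the effect of contracting $e$, because this surgery turns $W$ into the double of the exterior of $e$ in $M$. We write $[e]$ for the class $[\mu_e]=[\lambda_e]\in H_1(Y(\Gamma))$.

If $X$ is a compact 4-manifold with $H_1(X)=0$ and non-degenerate intersection lattice $\Lambda$, then we identify $H_1(\partial X)$ with $\Lambda^*/\Lambda$ in the usual way.

\begin{lem}\label{lem:fillings}
Let $H$ be a connected plane graph.
\begin{enumerate}[(i)]
\item $Y(H)$ bounds a smooth 4-manifold whose intersection lattice is that of the cut system of $H$.
\item $-Y(H)$ bounds a smooth 4-manifold whose intersection lattice is that of the flow system of $H$.
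\end{enumerate}
Both have $H_1=0$. In both, up to an overall sign, $[e]$ is the class of the functional $e$ in $\Lambda^*/\Lambda$.
\end{lem}
\begin{proof}
(i) We have $W=\partial(M\times I)$, and $H_2(M\times I)=\Z^V/\Z(1,\dots,1)$ carries the zero form. Attach 2-handles along the $K_e$ with framings $\lambda_e-\mu_e$. The core of each handle, together with $e\times I$, is a sphere $S_e$ of square $-1$. These spheres are disjoint, and we orient them so that $S_e\cdot x=e(x)$. Their orthogonal complement consists of the classes $x+\sum_ee(x)S_e$. Such a class has square $\sum_ee(x)^2$, and meets the cocore bounded by $\mu_e$ algebraically $e(x)$ times, up to an overall sign. Blowing down the $S_e$ gives the required manifold.

(ii) Attach the same 2-handles to the 4-dimensional 1-handlebody bounded by $W$. The $K_e$ generate $H_1(W)$, so the result has $H_1=0$. Its second homology is the kernel of $\Z^E\to H_1(W)$, which is $H_1(H)$. The doubles of the faces of $H$ show that, for any flow $\phi$, the cycle $\sum_ee(\phi)\lambda_e$ bounds in the exterior of the link. So $\phi$ has square $-\sum_ee(\phi)^2$. It meets the cocore bounded by $\mu_e$ algebraically $e(\phi)$ times. Now reverse the orientation.
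\end{proof}

\begin{lem}\label{lem:cover}
If $G$ is the white graph of a connected alternating diagram of $L$, then
\[Y(G)\cong\Sigma(L)\cong-Y(G^*).\]
Moreover, $Y(G,d)$ is the double branched cover of the diagram obtained by changing the crossing $d$.
\end{lem}
\begin{proof}
Compose the reflection in the sphere containing $G$ with the exchange of the two halves of $W$. The quotient of $W$ by this involution is the copy of $S^3$ obtained by flattening each vertex ball to a disc, and the branch set is the boundary of these discs. The knot $K_e$ is the preimage of $e$. By the Montesinos trick, the surgeries $\lambda_e\mp\mu_e$ correspond to attaching a half-twisted band along $e$, with handedness determined by the sign.

This gives the statement about $Y(G,d)$, and shows that $Y(G)\cong\pm\Sigma(L)$ with a sign independent of $G$. To find the sign, let $G$ consist of three parallel edges. Then $Y(G)$ and $\Sigma(L)$ both bound 4-manifolds with $H_1=0$ and form $\langle3\rangle$, and the linking form shows that the sign is $+$. Finally, $G^*$ is the white graph of the mirror diagram.
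\end{proof}

\subsection{Flat graphs}
A spatial graph is \emph{flat} if each of its cycles bounds a disc whose interior misses the graph. Plane graphs are flat. We use the following results, for which see Robertson, Seymour and Thomas \cite{RSTannounce,RST}.
\begin{enumerate}[(F1)]
\item Deleting an edge or contracting a non-loop edge preserves flatness.
\item (B\"ohme) In a flat graph, any family of cycles whose pairwise intersections are connected or empty bounds a family of discs whose interiors miss the graph and each other.
\item (Wu, Mason) Any two flat embeddings of a planar graph are ambient isotopic.
\end{enumerate}

We also need the following well-known source of examples.

\begin{lem}\label{lem:cone}
Let $G_0$ be a graph in the boundary of the unit ball $B\subseteq\mathbb R^3\subseteq S^3$, and let $F\subseteq G_0$ be finite. The union of $G_0$ with the radii ending in $F$ is flat. In particular, a graph which becomes planar on deleting one vertex has a flat embedding.
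\end{lem}
\begin{proof}
A cycle in $G_0$ bounds a disc outside $B$. Any other cycle consists of two radii and an arc $P\subseteq G_0$. Pushing $P$ slightly to one side in $\partial B$, with its ends fixed, gives arcs $P_t$ for $t\in[0,1]$ such that $P_1=P$ and the interior of $P_t$ misses $F$ for $t<1$. The union of the arcs $tP_t$ is the required disc. For the last statement, let $G_0$ be the complement of a small open neighbourhood of the vertex, and let $F$ be the set of loose ends.
\end{proof}

\begin{lem}\label{lem:invariance}
If $(\Gamma,d)$ is a flat marked graph and $(\Gamma/b\setminus c,d)$ is a reduction, then
\[Y(\Gamma,d)\cong Y(\Gamma/b\setminus c,d).\]
\end{lem}
\begin{proof}
Let $\{d,a,b\}$ be the bond and $\{d,a,c\}$ the cycle. We first find a sphere $S$ meeting $\Gamma$ transversely in three points, one on each of $d,a,b$. Contract a spanning tree of one side of the bond. The other edges of that side become loops at a single vertex, and by (F1) and (F2) they bound discs with disjoint interiors. Take $S$ to be the boundary of a regular neighbourhood of the union of this vertex and these discs.

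Let $\Delta$ be a disc bounded by the cycle, with interior missing $\Gamma$. In general position, $S\cap\Delta$ consists of one arc, running from $d$ to $a$, and some circles. Take a circle which is innermost in $\Delta$, bounding $\Delta_0\subseteq\Delta$. It also bounds a disc $S_0\subseteq S$ missing the arc. The sphere $S_0\cup\Delta_0$ can meet $\Gamma$ only in a single point of $b$. As $b$ is not a bridge, this sphere misses $\Gamma$. So we can replace $S_0$ by a push-off of $\Delta_0$. Repeating this, we may assume that $S\cap\Delta$ is a single arc.

In the exterior of the link in $W$, the sphere $S$, placed in the first copy of $M$, gives a pair of pants with boundary slopes $\mu_d,\mu_a,\mu_b$. The double of $\Delta\cap M$ gives a pair of pants with boundary slopes $\lambda_d,\lambda_a,\lambda_c$. They meet in one arc, which separates neither of them. Their boundaries intersect with opposite signs at the two ends of this arc. So, for suitable orientations, their oriented cut-and-paste is a connected surface of Euler characteristic $-2$ whose four boundary curves have slopes
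\[\lambda_d+\mu_d,\qquad\lambda_a-\mu_a,\qquad\mu_b,\qquad\lambda_c.\]
Perform the surgeries defining $Y(\Gamma,d)$ on every component except $K_b$ and $K_c$. The first two curves are capped off by discs. This gives an annulus in the exterior of $K_b\cup K_c$ with boundary slopes $\mu_b$ and $\lambda_c$.

A twist along this annulus restricts to Dehn twists of opposite handedness on the two boundary tori. Choose it to take $\lambda_b-\mu_b$ to $\lambda_b$. It then takes $\lambda_c-\mu_c$ to $-\mu_c$. Filling along these new slopes contracts $b$ and deletes $c$.
\end{proof}

\begin{prop}\label{prop:sphere}
If $(\Gamma,d)$ is unknotted, then $Y(\Gamma,d)\cong S^3$ for any flat embedding of $\Gamma$.
\end{prop}
\begin{proof}
By (F1) and Lemma~\ref{lem:invariance}, we may assume that $(\Gamma,d)$ is basic. It is then planar, so by (F3) we may use any plane embedding. By Lemma~\ref{lem:cover}, $Y(\Gamma,d)$ is the double branched cover of the associated alternating diagram with the crossing $d$ changed. This diagram is undone by removing nugatory crossings and making at most one Reidemeister~II move.
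\end{proof}

\subsection{The three operations}
\begin{prop}\label{prop:operations}
Let $(\Gamma,d)$ be obtained from a connected plane graph $H$ by a join, a split or a lantern move. Then $\Gamma$ has a flat embedding for which $Y(\Gamma,d)$ is obtained by integer surgery on a knot $\gamma\subseteq Y(H)$. Up to sign, the homology class of $\gamma$ is:
\begin{enumerate}[(i)]
\item for a join, the sum of the $[e]$ along any path in $H$ between the ends of $d$;
\item for a split, $[a]+[c]$, where $a$ and $c$ are oriented away from $w$;
\item for a lantern move, $[a]+[c]$, where $a$ and $c$ are oriented along the path.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Deleting an end of $d$ makes $\Gamma$ planar, so Lemma~\ref{lem:cone} provides a flat embedding. By (F1) and (F3), $\Gamma\setminus d$ is isotopic to the plane graph $H$. Take $\gamma=K_d$.

(ii) Deleting $v$ makes $\Gamma$ planar, so again there is a flat embedding. This time $\Gamma/d$ is isotopic to $H$. Thus $Y(H)$ and $Y(\Gamma,d)$ differ only in having slopes $\lambda_d$ and $\lambda_d+\mu_d$ on $K_d$, and these are at distance one. Let $\gamma$ be the core of the $\lambda_d$-filling. It is isotopic to $\mu_d$, and the sphere around $v$ shows that $[\mu_d]=\pm([\mu_a]+[\mu_c])$.

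(iii) As $a$ and $b$ form a corner, we can add $r$ to $H$ in the sphere so that $a,b,r$ bound a face $T$. Remove $c$ and a small open neighbourhood of $v_3$, and call the result $G_0$. Apply Lemma~\ref{lem:cone}, with $F$ consisting of the loose ends and $v_0,v_1,v_2$. The last three radii serve as $d,s,c$, so we obtain a flat embedding of $H\cup\{r,s,d\}$. It contains a flat copy of $\Gamma$ and, by (F3), a copy of $H$ isotopic to the plane one.

The cone on $T$ is a tetrahedron meeting the graph exactly in its edges $a,b,c,d,r,s$. It contains a disc $Q$ bounded by the cycle $a,b,c,d$, such that $r$ and $s$ are push-offs of the diagonals of $Q$ to opposite sides. The double of $Q\cap M$ is a four-holed sphere $\widehat Q\subseteq W$ with boundary $K_a\cup K_b\cup K_c\cup K_d$. The knots $K_r$ and $K_s$ are push-offs of curves in $\widehat Q$ which meet twice. The first separates $K_a\cup K_b$ from $K_c\cup K_d$, and the second separates $K_b\cup K_c$ from $K_a\cup K_d$. On all six knots the surface framing is $\lambda_e$.

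Surgery with coefficient $\mp1$ on a curve in $\widehat Q$ amounts to cutting along $\widehat Q$ and regluing by a Dehn twist $\tau^{\pm1}$. Ignoring the surgeries that they have in common, $Y(H)$ is therefore obtained by regluing with $\tau_a\tau_b\tau_c$, and $Y(\Gamma,d)$ by regluing with $\tau_r\tau_s\tau_d^{-1}$, up to the order of the first two factors. For either order, the lantern relation \cite[Section~5.1]{FarbMargalit} provides a curve $\gamma\subseteq\widehat Q$ separating $K_a\cup K_c$ from $K_b\cup K_d$ such that
\[\tau_r\tau_s\tau_d^{-1}=\tau_a\tau_b\tau_c\tau_\gamma^{-1}.\]
So $Y(\Gamma,d)$ is obtained from $Y(H)$ by integer surgery on $\gamma$. The pair of pants bounded by $\gamma$, $K_a$ and $K_c$ gives the homology class.
\end{proof}

\section{The main results}\label{sec:main}

\subsection{From changemaker pairs to marked graphs}
\begin{lem}\label{lem:unknotted}
Let $(\Gamma,d)$ be a marked graph, and let $E\cup\{d\}$ be either its cut system or its flow system. If $(E,d)$ is a changemaker pair, then $(\Gamma,d)$ is unknotted.
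\end{lem}
\begin{proof}
We use induction on the number of edges. If $d=0$, then \eqref{eq:form} and (U3) show that the non-zero edges of $E$ form a basis. If $d$ is non-zero and equals an oriented edge $a\in E$, then the same holds for $E\setminus a$. In either case $(\Gamma,d)$ is basic.

Otherwise Lemma~\ref{lem:bound} gives $d=a+c$ for non-zero oriented edges $a,c\in E$. These are independent, because $d$ is primitive. So $\{d,a,c\}$ is a minimal dependent set. The vector $\nu_1$ is primitive and still has minimal support in $E\cup\{d\}$. By (U1) it is a bond of this system, so $\sigma_1=d(\nu_1)=1$. By Lemma~\ref{lem:reduce}(i), we may take its support to be $\{d,a,a'\}$, and $(E/a'\setminus c,d)$ is a changemaker pair.

For the cut system, this pair comes from $(\Gamma/a'\setminus c,d)$. For the flow system, $\{d,a,c\}$ is a bond of $\Gamma$ and $\{d,a,a'\}$ is a cycle, and the pair comes from $(\Gamma/c\setminus a',d)$. In both cases this is a reduction of $(\Gamma,d)$, and it is unknotted by induction.
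\end{proof}

\begin{prop}\label{prop:construct}
Let $G$ be a connected plane graph with cut system $E$, and let $(E,\delta)$ be a changemaker pair with $\delta\neq0$. After replacing $G$ by a model, there is a join, split or lantern move on some $H\in\{G,G^*\}$ which yields an unknotted marked graph. Moreover, the class of the knot $\gamma$ in Proposition~\ref{prop:operations} is $\pm\delta\in\Lambda^*/\Lambda$. Here we use Lemma~\ref{lem:fillings}(i) if $H=G$ and Lemma~\ref{lem:fillings}(ii) if $H=G^*$.
\end{prop}
\begin{proof}
If $\delta$ is an edge, then we add $d$ parallel to it and apply Lemma~\ref{lem:unknotted}. Otherwise $\delta=a+c$ by Lemma~\ref{lem:bound}, where $a$ and $c$ are not loops.

We may take $a$ and $c$ to be distinct. Indeed, suppose that $\delta=2a$, and let $x$ equal $1$ at the tail of $a$, $-1$ at its head and $0$ elsewhere. Then $\delta(x)=4$, so Lemma~\ref{lem:bound} shows that there is another edge parallel to $a$. Also, neither $a$ nor $c$ is a bridge, since a vector with $\norm{x}=1$ and $\delta(x)=\pm1$ would violate \eqref{eq:form}. So they are not loops in $G^*$ either.

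By Proposition~\ref{prop:close}, we may assume that $a$ and $c$ are close. In each case below, Proposition~\ref{prop:operations} gives $[\gamma]=\pm([a]+[c])$. So we need only check the hypothesis of Lemma~\ref{lem:unknotted}.

\medskip
\noindent\textbf{Case (A).} Choose $H$ so that $a$ and $c$ share a vertex $w$ of $H$. If they form a directed path through $w$, then we join the ends of this path. Otherwise we split $a$ and $c$ off $w$.

For a join on $G$, the cut system of $\Gamma$ is $E\cup\{d\}$ with $d=\pm\delta$. For a split on $G^*$, the same is true of the flow system of $\Gamma$. So in these cases there is nothing more to check.

For a split on $G$ we use the cut system of $\Gamma$, and for a join on $G^*$ we use the flow system. Either is defined on $\Lambda\oplus\Z\nu$, where $\Lambda=\ker d$ and $\nu$ has support $\{a,c,d\}$, with $a(\nu)=c(\nu)=d(\nu)=1$. For $x\in\Lambda$ and $t\in\Z$, we have
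\[\sum_{e\neq d}e(x+t\nu)^2=\norm{x}+2t\delta(x)+2t^2=t^2+(t+\delta(x))^2+\sum_jf_j(x)^2.\]
Put $f_0=t+\delta(x)$. Then $f_0,\dots,f_n$ is a basis of the dual lattice and $d=t=f_0-\sum\sigma_jf_j$. The coefficients $(1,-\sigma_1,\dots,-\sigma_n)$ satisfy \eqref{eq:cm}, as required.

\medskip
\noindent\textbf{Case (B).} We may assume that (A) fails, so that $a$ and $c$ have no common vertex in either $G$ or $G^*$.

If $b$ and $c$ are aligned at a vertex, then $a,b,c$ is a path through four distinct vertices of $H=G$. Along it, $a$ and $c$ point one way and $b$ points the other. Perform the lantern move. The cut system of $\Gamma$ is obtained from $E$ by replacing $a,b,c$ with
\begin{equation}\label{eq:newedges}
a-b,\qquad c-b,\qquad d=a-b+c.
\end{equation}

If $b$ and $c$ are aligned at a face, then $a,b,c$ is a directed path through four distinct vertices of $H=G^*$, in which $a$ and $b$ again form a corner. We may suppose that it runs from $v_0$ to $v_3$. Perform the lantern move. A flow on $H$ with values $a,b,c$ along the path corresponds to the flow on $\Gamma$ which carries $a-b$ from $v_3$ to $v_1$, $c-b$ from $v_2$ to $v_0$, and $a-b+c$ from $v_0$ to $v_3$. This correspondence is bijective. So the flow system of $\Gamma$ is also given by \eqref{eq:newedges}.

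In both cases, the identity
\[a^2+b^2+c^2-(a+c)^2=(a-b)^2+(c-b)^2-(a-b+c)^2\]
shows that \eqref{eq:form} holds for the new pair, with the same $f_j$. The bonds $\nu_k$ of Lemma~\ref{lem:standard} are indicator functions on the vertices of $G$. As $a$ and $b$ are aligned at a vertex of $G$, we have $|a(\nu_k)-b(\nu_k)|\leq1$. Hence $|d(\nu_k)|\leq2$, and Remark~\ref{rem:criterion} completes the proof.
\end{proof}

\subsection{Realization}
Recall that a negative-definite 4-manifold is \emph{sharp} if the Ozsv\'ath--Szab\'o inequality $c_1(\mathfrak s)^2+b_2\leq4d$ is attained for every spin$^c$ structure on its boundary. For a non-split alternating link, $-\Sigma(L)$ is an $L$-space, and it bounds a sharp manifold with $H_1=0$ and form $-\Lambda_D$ \cite{OSdouble}.

\begin{lem}\label{lem:sharp}
If $X$ is a smooth 4-manifold with $\partial X=\Sigma(L)$, $H_1(X)=0$ and intersection lattice $\Lambda_D$, then $-X$ is sharp.
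\end{lem}
\begin{proof}
The manifold $X$ identifies the spin$^c$ structures $\mathfrak t$ on $\Sigma(L)$ with the classes in $\Char(\Lambda_D)/2\Lambda_D$. Let $m_X(\mathfrak t)$ be the minimum of $\norm{\chi}-b_2(X)$ over the class of $\mathfrak t$. Then $4d(\Sigma(L),\mathfrak t)\leq m_X(\mathfrak t)$ \cite[Theorem~9.6]{OSabs}, and sharpness means that equality always holds. The sum $\sum_{\mathfrak t}m_X(\mathfrak t)$ depends only on the lattice. Comparing with the sharp manifold of \cite{OSdouble}, we see that it equals $\sum_{\mathfrak t}4d(\Sigma(L),\mathfrak t)$. So equality holds for each $\mathfrak t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implication $(i)\Rightarrow(ii)$ is Greene's obstruction. Conversely, suppose that $\Lambda=\Lambda_D=\langle\sigma\rangle^\bot$. If $p\leq2$, then $L$ is the unknot or the Hopf link, and we take $\kappa$ to be the unknot. So assume that $p\geq3$.

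Let $\delta(x)=x\cdot\e_0$, and apply Proposition~\ref{prop:construct} to the white graph of $D$. Changing the model does not change $\Sigma(L)$. By Lemmas~\ref{lem:fillings} and~\ref{lem:cover}, $\Sigma(L)$ bounds a 4-manifold $X$ with $H_1(X)=0$ and lattice $\Lambda$. By Propositions~\ref{prop:sphere} and~\ref{prop:operations}, there is a knot $\gamma\subseteq\partial X$ in the class $\pm\delta$ with an integer surgery to $S^3$. Attaching the corresponding 2-handle and a 4-handle to $X$ gives a closed manifold $Z$.

We have $H_2(Z)=\Lambda\oplus\Z\eta$ as groups. After changing the sign of $\eta$ and adding an element of $\Lambda$, we may assume that $\eta\cdot x=\delta(x)$ for all $x\in\Lambda$. The lattice $\Lambda$ has discriminant $p$, and the projection of $\e_0$ to $\Lambda\otimes\Q$ has norm $1-1/p$. Since $H_2(Z)$ is unimodular,
\[\pm1=p\Big(\eta\cdot\eta-1+\frac1p\Big)=p(\eta\cdot\eta-1)+1.\]
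As $p\geq3$, this forces $\eta\cdot\eta=1$. Sending $\eta$ to $\e_0$ therefore extends the inclusion of $\Lambda$ to an isometry $H_2(Z)\cong\Z^{n+1}$.

The complement of $X$ in $Z$ is the trace of a surgery on a knot $\kappa'$, and its boundary is $-\Sigma(L)$. Its second homology is generated by a class of square $\pm p$ orthogonal to $\Lambda$. This class must be $\pm\sigma$. Thus $-\Sigma(L)\cong S^3_p(\kappa')$, and the mirror image $\kappa$ of $\kappa'$ satisfies (i).

Finally, when an $L$-space $S^3_p(\kappa')$ bounds a sharp manifold $-X$, formula \eqref{eq:torsion} holds with $\sigma$ the class of the generator of the trace in its union with $X$ \cite[Lemma~2.5]{GreeneCabling}, \cite[Section~2.3]{Thesis}. By Lemma~\ref{lem:sharp}, this applies here.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
Suppose that $\Sigma(L)$ arises by integer surgery. Reflecting exchanges the two Tait graphs, so we may assume that the slope is $-p<0$. Then $\Lambda_D$ is a $p$-changemaker lattice. If $p=1$, then the white graph is a single vertex, and adding a loop gives a basic marked graph. If $p>1$, then Proposition~\ref{prop:construct} applies. The converse follows from Lemma~\ref{lem:cover} and Propositions~\ref{prop:sphere} and~\ref{prop:operations}, since mutation preserves the double branched cover.
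\end{proof}

\subsection{A knot with a single alternating surgery}
\begin{proof}[Proof of Theorem~\ref{thm:example}]
Take the changemaker vector $\sigma=(1,1,2,3,5,5,8,11)$, which has norm $250$. The vectors
\begin{align*}
v_0&=-\e_0+\e_1, & v_4&=\e_4-\e_5,\\
v_1&=\e_0+\e_1-\e_2, & v_5&=-\e_3-\e_4+\e_6,\\
v_2&=-\e_1-\e_2+\e_3, & v_6&=-\e_3-\e_6+\e_7,\\
v_3&=\e_2+\e_3-\e_4, & v_7&=-\e_1+\e_2+\e_4+\e_5-\e_7
\end{align*}
span $\langle\sigma\rangle^\bot$ and sum to zero. Their pairings identify $\langle\sigma\rangle^\bot$ with the graph lattice of the graph $G$ with vertices $0,\dots,7$ and edges
\[02,\ 07,\ 13,\ 17,\ 17,\ 25,\ 26,\ 34,\ 36,\ 45,\ 57,\ 67.\]
This graph is planar, since it is obtained from the wheel with hub $7$ and rim $2,5,3,6$ by subdividing three edges and then doubling an edge. It has no loops or bridges. By Theorem~\ref{thm:main}, and after reflecting, there is a knot $\kappa$ with stable coefficients $(2,3,5,5,8,11)$ for which $250$ is an alternating surgery slope. These coefficients give $N=248+2=250$.

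The $249$-changemaker lattice with these stable coefficients is $\{x\in\langle\sigma\rangle^\bot\mid x\cdot\e_0=0\}$. This is the graph lattice of the graph obtained from $G$ by identifying the vertices $0$ and $1$. That graph contains a subdivided $K_{3,3}$ with parts $\{2,3,7\}$ and $\{0=1,5,6\}$. Connected loopless graphs with isomorphic graph lattices are 2-isomorphic \cite[Theorem~3.8]{GreeneMutation}, and 2-isomorphism preserves planarity. So this lattice is not a Goeritz lattice.

By \cite[Corollary~5.3]{Thesis}, no knot with the Alexander polynomial of $\kappa$ has $249$ as an alternating surgery slope. It now follows from \cite[Theorem~1.2]{BKM}, as quoted in the introduction, first that this polynomial does not occur in $\mathcal D$, and then that $250$ is the only alternating surgery slope of $\kappa$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol} I.~Agol, \emph{Chainmail links and $L$-spaces}, arXiv:2306.10918.

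\bibitem{BKM} K.~L. Baker, M.~Kegel and D.~McCoy, \emph{The search for alternating surgeries}, arXiv:2409.09842.

\bibitem{BakerLuecke} K.~L. Baker and J.~Luecke, \emph{Asymmetric L-space knots}, Geom. Topol. 24 (2020), 2287--2359.

\bibitem{PrismI} W.~Ballinger, C.~C.-Y. Hsu, W.~Mackey, Y.~Ni, T.~Ochse and F.~Vafaee, \emph{The prism manifold realization problem}, Algebr. Geom. Topol. 20 (2020), 757--816.

\bibitem{PrismII} W.~Ballinger, Y.~Ni, T.~Ochse and F.~Vafaee, \emph{The prism manifold realization problem II} and \emph{III}, arXiv:1710.00089 and arXiv:1808.05321.

\bibitem{Brown} J.~L. Brown, Jr., \emph{Note on complete sequences of integers}, Amer. Math. Monthly 68 (1961), 557--560.

\bibitem{FarbMargalit} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{GreeneMutation} J.~E. Greene, \emph{Lattices, graphs, and Conway mutation}, Invent. Math. 192 (2013), 717--750.

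\bibitem{GreeneLRP} J.~E. Greene, \emph{The lens space realization problem}, Ann. of Math. 177 (2013), 449--511.

\bibitem{GreeneCabling} J.~E. Greene, \emph{L-space surgeries, genus bounds, and the cabling conjecture}, J. Differential Geom. 100 (2015), 491--506.

\bibitem{McCoyNonint} D.~McCoy, \emph{Non-integer surgery and branched double covers of alternating knots}, J. Lond. Math. Soc. 92 (2015), 311--337.

\bibitem{Thesis} D.~McCoy, \emph{Alternating surgeries}, PhD thesis, University of Glasgow, 2016, arXiv:1606.05564.

\bibitem{McCoyUnknot} D.~McCoy, \emph{Alternating knots with unknotting number one}, Adv. Math. 305 (2017), 757--802.

\bibitem{OSabs} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary}, Adv. Math. 173 (2003), 179--261.

\bibitem{OSdouble} P.~Ozsv\'ath and Z.~Szab\'o, \emph{On the Heegaard Floer homology of branched double-covers}, Adv. Math. 194 (2005), 1--33.

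\bibitem{RSTannounce} N.~Robertson, P.~D. Seymour and R.~Thomas, \emph{Linkless embeddings of graphs in $3$-space}, Bull. Amer. Math. Soc. 28 (1993), 84--89.

\bibitem{RST} N.~Robertson, P.~D. Seymour and R.~Thomas, \emph{Sachs' linkless embedding conjecture}, J. Combin. Theory Ser. B 64 (1995), 185--227.

\bibitem{Schrijver} A.~Schrijver, \emph{Theory of linear and integer programming}, Wiley, 1986.

\bibitem{Tsukamoto} T.~Tsukamoto, \emph{The almost alternating diagrams of the trivial knot}, J. Topol. 2 (2009), 77--104.

\bibitem{Tutte} W.~T. Tutte, \emph{Lectures on matroids}, J. Res. Nat. Bur. Standards 69B (1965), 1--47.

\end{thebibliography}

\end{document}
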